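\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\title{Restriction of toral eigenfunctions to convex hypersurfaces\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} We study the restriction problem of Bourgain and Rudnick for eigenfunctions on flat tori. Let $\Sigma$ be a smooth compact hypersurface with positive principal curvatures in a flat torus $\T$ of dimension $d\ge 2$. We prove that every eigenfunction $u$ of the Laplacian satisfies $\|u\|_{L^2(\Sigma)}\le C\|u\|_{L^2(\T)}$, with $C$ independent of the eigenvalue. Bourgain and Rudnick obtained such a bound for $d=2,3$ and conjectured it in general. We treat the dual inequality as an estimate for a spherical average, analogous to one used by Iosevich and Rudnev for the distance problem over finite fields. The proof combines Gauss integrals, Diophantine approximation and an induction on the dimension. \end{abstract}

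\tableofcontents

\section{Introduction}

Let $M$ be a compact Riemannian manifold and let $-\Delta u=4\pi^2R^2u$ on $M$, $R\ge1$. The restriction problem asks how large $u$ can be on a smooth compact hypersurface $\Sigma\subset M$. If the second fundamental form of $\Sigma$ is definite, then
\begin{equation}\label{general} \|u\|_{L^2(\Sigma)}\lesssim R^{\frac16}\|u\|_{L^2(M)}, \end{equation}
and the exponent is attained on the round sphere. See Tataru (\cite{Ta98}), Burq, G\'erard and Tzvetkov (\cite{BGT07}) and Hu (\cite{Hu09}).

We write $X\lesssim Y$, or $X=O(Y)$, when $|X|\le CY$ with a constant that is independent of the frequency, and $X\approx Y$ when $X\lesssim Y\lesssim X$. Surface measure is denoted by $\sigma$, and $e(t)=e^{2\pi it}$.

On a flat torus an eigenfunction is a trigonometric polynomial whose frequencies are lattice points on a sphere, and much more than (\ref{general}) should be true. Bourgain and Rudnick (\cite{BR09}, \cite{BR12}) proved that for real analytic hypersurfaces of non-zero curvature in $\R^d/\Z^d$, $d=2,3$, the two norms in (\ref{general}) are comparable once $R$ is large. They conjectured that the same holds in every dimension. We consider the following case of their conjecture, stated here without analyticity and for arbitrary tori.

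\begin{conjecture}\label{conjecture} Let $\T$ be a flat torus of dimension $d\ge2$, and let $\Sigma\subset\T$ be a smooth compact hypersurface with definite second fundamental form. Then every eigenfunction $u$ of the Laplacian on $\T$ satisfies
$$ \|u\|_{L^2(\Sigma)}\le C_{\Sigma}\|u\|_{L^2(\T)}. $$ \end{conjecture}

To our knowledge, for $d\ge4$ this was open even when $\Sigma$ is a round sphere. The proofs for $d=2,3$ rest on the fact that small spherical caps contain few lattice points. In higher dimensions the caps contain too many points for those arguments.

In this paper we prove Conjecture \ref{conjecture}. The full conjecture of Bourgain and Rudnick also asserts a lower bound, and an upper bound for analytic hypersurfaces that are not convex. We do not prove either of these.

By duality, Conjecture \ref{conjecture} on $\R^d/\Z^d$ is the estimate
\begin{equation}\label{dual} \sum_{\{k\in\Z^d:\,|k|=R\}}|\widehat{F\sigma}(k)|^2\lesssim\|F\|^2_{L^2(\Sigma)}. \end{equation}
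The left side is a lattice version of Mattila's spherical average (\cite{Mat87}). Iosevich and Rudnev (\cite{IR07}) estimate the corresponding average over a finite field in three steps. They open the square, they detect the sphere by additive characters of the variable $|k|^2$, and they evaluate the resulting Gauss sums by completing the square. A Kloosterman sum remains, and Weil's bound finishes their argument.

Our formulation in terms of Gauss integrals parallels these steps. What remains in our case is a sum of operators, one for each passage of a long geodesic near $\Sigma$. We obtain no cancellation in this sum, and the triangle inequality alone would lose a power of $\log R$. The loss is removed by a dichotomy. If the direction of the geodesic is not close to a short lattice vector, convexity forces most passages to miss the relevant part of $\Sigma$. If it is close to one, the frequencies lie on few parallel hyperplanes, and we can lower the dimension.

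\subsection{Statement of results}

\begin{definition} An \emph{ovaloid} in $\R^d$ is a $C^\infty$ hypersurface $\Sigma$ with positive principal curvatures that bounds a compact convex body. We denote its outer unit normal by $n(x)$, and the inverse of the Gauss map by $p:S^{d-1}\to\Sigma$. A family of ovaloids is \emph{bounded} if the curvatures are uniformly bounded and the maps $p$ are uniformly bounded in each $C^l$. An ovaloid in $\R$ is a pair of points with counting measure. In a bounded family these points stay bounded and stay apart. \end{definition}

The induction requires arbitrary cosets of arbitrary lattices. Fix $\ell>0$. Let $\Lambda\subset\R^d$ be a lattice whose non-zero vectors have length at least $\ell$, let $k_0\in\R^d$ and $\lambda\in\R$, and put
$$ S=\{k\in k_0+\Lambda:\ \big||k|^2-\lambda\big|\le1\}. $$
For a sequence of coefficients we write $\|a\|^2=\sum|a_k|^2$.

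\begin{theorem}\label{main} Let $\Sigma$ be an ovaloid in $\R^d$, $d\ge1$. Then
$$ \int_\Sigma\Big|\sum_{k\in S}a_ke(k\cdot x)\Big|^2d\sigma(x)\le C\|a\|^2. $$
The constant depends only on $d$, $\ell$ and $\Sigma$, and it is uniform on bounded families of ovaloids. \end{theorem}

\begin{corollary}\label{quasimode} Conjecture \ref{conjecture} holds. More generally, with $\T$ and $\Sigma$ as there, for all $u\in H^2(\T)$ and $E\in\R$,
$$ \|u\|_{L^2(\Sigma)}\le C_\Sigma\left(\|u\|_{L^2(\T)}+\|(\Delta+E)u\|_{L^2(\T)}\right). $$ \end{corollary}

In particular, the uniform bound holds for the eigenfunctions of $-\Delta+V$, for any bounded real potential $V$.

\begin{corollary}\label{schrodinger} With $\T$ and $\Sigma$ as in Conjecture \ref{conjecture},
$$ \|e^{it\Delta}u\|_{L^2([0,1]\times\Sigma)}\le C_\Sigma\|u\|_{L^2(\T)}. $$ \end{corollary}

\begin{remark} The width $1$ in the definition of $S$ cannot be replaced by a quantity that tends to infinity with $\lambda$, however slowly, when $d\ge2$. See Section 6. \end{remark}

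The main step is an estimate for frequencies in one cap. Such waves travel in nearly the same direction $\omega$. We measure them on a set of codimension two, modelled on the set where lines of direction $\omega$ touch $\Sigma$. For $1\le r\le R^{2/3}$ put
$$ N(r)=\min\{r,\ Rr^{-\frac32}\},\qquad \kappa=\frac1{8d+24}. $$

\begin{theorem}\label{cap} Let $d\ge2$, $\lambda=R^2$, $1\le r\le R^{2/3}$ and $|\omega|=1$. Let $g(x)=\sum a_ke(k\cdot x)$, where $k\in S$ and $|k-R\omega|\le2dr$. Let $\Sigma'$ be an ovaloid in $\omega^\perp$, and let $\zeta$ be a smooth real function on $\Sigma'$. Then
$$ \int_{\Sigma'}|g(y+\zeta(y)\omega)|^2d\sigma(y)\le Cr^{\frac12}N(r)^{-\kappa}\|a\|^2. $$
For given $d$ and $\ell$, the constant is uniform when $\Sigma'$ ranges over a bounded family and $\zeta$ over a bounded subset of $C^\infty$. \end{theorem}

\subsection{Related work} Hezari and Rivi\`ere (\cite{HR20}) proved equidistribution on curved hypersurfaces for a density one subsequence of any orthonormal basis of toral eigenfunctions. Huang and Zhang (\cite{HZ21}) treated totally geodesic submanifolds. Burq, Germain, Sorella and Zhu (\cite{BGSZ25}) studied trace inequalities for general measures.

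Several of our tools come from elsewhere. Quadratic exponential sums were applied to $L^p$ norms of toral eigenfunctions by Bourgain (\cite{B93}). Thickening the sphere before using Poisson summation is classical in lattice point problems. The dyadic decomposition by angle of incidence is the usual one for operators with fold singularities; see \cite{GS94}. Separating rational directions and passing to tori of lower dimension is familiar from the study of quantum limits (\cite{Ja97}, \cite{AM14}).

\section{The spherical average over a cap and Poisson summation}

We begin with the plan of the induction and some reductions. If $d=1$, or if $\lambda$ is bounded above, then $\#S\lesssim1$ and there is nothing to prove. So let $d\ge2$ and $\lambda=R^2$, with $R$ as large as we wish. In Sections 2--4 we deduce Theorem \ref{cap} in dimension $d$ from Theorem \ref{main} in dimension $d-1$. In Section 5 we deduce Theorem \ref{main} in dimension $d$ from Theorem \ref{cap}. All implied constants have the uniformity stated in these theorems.

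We are free to enlarge $\Lambda$. By reduction theory it has a basis $b_1,\dots,b_d$ with $\prod|b_i|\lesssim\det\Lambda$. The vectors $b_i/\lceil|b_i|\rceil$ have lengths $\approx1$ and determinant $\approx1$, and they generate a lattice containing $\Lambda$. We may therefore assume that $\Lambda$ and its dual lattice $\Gamma$ both have covolume $\approx1$ and shortest vector of length $\approx1$.

We use three standard facts about a bounded family of ovaloids.

\begin{itemize}
\item[(O1)] For $x,\tilde x\in\Sigma$ we have $n(x)\cdot(x-\tilde x)\gtrsim|x-\tilde x|^2$ and $|n(x)-n(\tilde x)|\lesssim|x-\tilde x|$.
\item[(O2)] Let $\pi_\omega$ be the orthogonal projection onto $\omega^\perp$. The restriction of $\pi_\omega\circ p$ to the unit sphere of $\omega^\perp$ is the inverse Gauss map of an ovaloid in $\omega^\perp$, and these ovaloids form a bounded family. Indeed, $p$ is the gradient of the support function, and projecting a convex body restricts its support function.
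\item[(O3)] Suppose that $\tilde p$ ranges over a bounded subset of $C^\infty$ and is sufficiently close to $p$ in $C^2$. Then $\tilde p$ is a diffeomorphism, with Jacobian $\approx1$, onto an ovaloid, and these ovaloids form a bounded family. Indeed, $\tilde p$ is still an embedding with positive curvatures, so its image bounds a convex body.
\end{itemize}

Now consider the setting of Theorem \ref{cap}. Choose coordinates $x=(x',x_d)$ in which $\omega=(0,\dots,0,1)$, and put $X(y)=(y,\zeta(y))$. Write $k=(\xi,R+j)$. A frequency of $g$ satisfies $|\xi|,|j|\lesssim r$ and $\big|2Rj+j^2+|\xi|^2\big|\le1$. Since $r^3\le R^2$, it follows that
\begin{equation}\label{parabola} |j|\lesssim\frac{r^2}{R},\qquad \big|2Rj+|\xi|^2\big|\lesssim1+\frac{r^4}{R^2}\lesssim r. \end{equation}

Let $r^{-1/2}\le\epsilon\le1$ be a parameter, and put $L=\epsilon R/r$, so that $1\le L\le R$. By (\ref{parabola}) we can fix $\psi\ge0$ in $C_c^\infty(\R^{d-1})$, and a Schwartz function $\chi\ge0$ with compactly supported Fourier transform, such that
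$$ w(k)=\chi\Big(\frac{\epsilon(2Rj+|\xi|^2)}{r}\Big)\psi\Big(\frac{\xi}{r}\Big) $$
is at least $1$ at every frequency of $g$. Neither $\psi$ nor $\chi$ depends on $R$, $r$ or $\epsilon$.

Let $P\subset\Sigma'$ be measurable. For $F\in L^2(P)$ put $\widehat\mu(k)=\int_Pe(-k\cdot X(y))F(y)d\sigma(y)$. By the Cauchy--Schwarz inequality,
$$ \Big|\int_Pg(X(y))\overline{F(y)}d\sigma(y)\Big|^2\le\|a\|^2\mathcal A(F),\qquad \mathcal A(F)=\sum_{k\in k_0+\Lambda}w(k)|\widehat\mu(k)|^2. $$
This is the spherical average that we shall estimate. Opening the square and applying Poisson summation, we get
$$ \mathcal A(F)=\frac1{\det\Lambda}\sum_{m\in\Gamma}e(-k_0\cdot m)\iint\check w(X(y)-X(\tilde y)+m)\overline{F(y)}F(\tilde y)\,d\sigma(y)d\sigma(\tilde y), $$
where $\check w(z)=\int w(k)e(k\cdot z)dk$. The change of variables $s=2Rj+|\xi|^2$ gives
$$ \check w(z)=\frac1{2L}\,e(Rz_d)\,\check\chi\Big(\frac{z_d}{2L}\Big)\,G\Big(z',\frac{z_d}{2R}\Big), $$
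where $G$ is the Gauss integral
$$ G(z',t)=\int_{\R^{d-1}}\psi(\xi/r)\,e(\xi\cdot z'-t|\xi|^2)\,d\xi. $$

Since $\check\chi$ has compact support and $\zeta$ is bounded, only vectors $m$ with $|m_d|\le C_1L$ contribute. For these we write $\check\chi(z_d/2L)=\int\chi(s)e(sz_d/2L)ds$, and we absorb the unimodular factor $e(-(R+s/2L)\zeta)$ into $F$. Define
$$ T_mH(y)=\int G\Big(y-\tilde y+m',\frac{\zeta(y)-\zeta(\tilde y)+m_d}{2R}\Big)H(\tilde y)\,d\sigma(\tilde y). $$
We have shown that
\begin{equation}\label{average} \int_P|g(X(y))|^2d\sigma(y)\lesssim\|a\|^2\sup_H\ \frac1L\sum_{\substack{m\in\Gamma\\ |m_d|\le C_1L}}|\langle T_mH,H\rangle|, \end{equation}
where the supremum is over unit vectors $H\in L^2(P)$.

\section{Estimation of Gauss integrals}

There is a constant $C_2$ such that, for every $A$,
\begin{equation}\label{decay} |G(z',t)|\le C_Ar^{d-1}(1+r|z'|)^{-A}\quad\text{if}\quad|z'|\ge C_2r|t|. \end{equation}
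To see this, replace $\xi$ by $r\xi$. On the support of $\psi$ the phase then has gradient of size $\approx r|z'|$ and second derivatives $O(r|z'|)$, and we integrate by parts.

Call $P\subset\Sigma'$ \emph{small} if its diameter is below a sufficiently small constant, depending only on the bounded family.

\begin{lemma}\label{gauss} Let $P$ be small, and consider $T_m$ as an operator on $L^2(P)$. Then $\|T_m\|\lesssim r$ for every $m$. Moreover, for each $B$ there is $C_B$ such that
$$ \|T_m\|\le C_B\Big(\frac R{|m_d|}\Big)^{\frac12}\quad\text{if}\quad|m'|\le B,\quad C_B\le|m_d|\le C_1R. $$ \end{lemma}

\begin{proof} Put $\widetilde H(\xi)=\int H(y)e(-\xi\cdot y+|\xi|^2\zeta(y)/2R)d\sigma(y)$. Then
$$ \langle T_mH_1,H_2\rangle=\int\psi(\xi/r)\,e\big(\xi\cdot m'-|\xi|^2m_d/2R\big)\,\widetilde H_1(\xi)\overline{\widetilde H_2(\xi)}\,d\xi. $$
As $\psi\ge0$, this gives $\|T_m\|\le\|T_0\|$. In the kernel of $T_0$ we have $r|t|\lesssim R^{-1/3}|y-\tilde y|$, so (\ref{decay}) applies. The dimension of $\Sigma'$ is $d-2$, and Schur's test yields $\|T_0\|\lesssim r^{d-1}r^{-(d-2)}=r$.

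For the second estimate put $\tau=R/|m_d|\gtrsim1$. By the first estimate we may assume that $\tau\le r^2$. Completing the square, we obtain
\begin{equation}\label{square} G(z',t)=(2it)^{-\frac{d-1}2}\int_{\R^{d-1}}r^{d-1}\check\psi(rv)\,e\Big(\frac{|z'-v|^2}{4t}\Big)dv. \end{equation}
In the kernel of $T_m$ we have $t=m_dD/2R$, where
$$ D=D(y,\tilde y)=1+\frac{\zeta(y)-\zeta(\tilde y)}{m_d} $$
is close to $1$. The region $|v|\ge1$ contributes $O(\tau^{(d-1)/2}r^{-d})=O(1)$ to the kernel, which is acceptable.

The function $r^{d-1}\check\psi(rv)$ has bounded $L^1$ norm. So it suffices to show, uniformly for $|v|\le1$, that the operator with kernel
$$ D^{-\frac{d-1}2}e(\pm\tau\Phi/2),\qquad \Phi(y,\tilde y)=|y-\tilde y+m'-v|^2/D, $$
has norm $O(\tau^{-(d-2)/2})$ on $L^2(P)$. This is obvious for $d=2$. For $d\ge3$, write a neighborhood of $P$ as a graph over a small ball $U$ in a tangent plane. In these coordinates $D$ and $\Phi$ are bounded in $C^\infty$. If $D$ is replaced by $1$, the mixed Hessian of $\Phi$ is $-2I+O(\operatorname{diam}U)$, whatever $m'$ and $v$ are. Restoring $D$ changes it by $O_B(1/|m_d|)$. Hence $\|\partial_y\partial_{\tilde y}\Phi+2I\|\le1$ if $P$ is small and $C_B$ is large. After inserting smooth cutoffs equal to $1$ on $P$, we conclude by the next lemma. \end{proof}

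The following is a case of H\"ormander's theorem (\cite{Ho73}); see also \cite[Chapter IX]{St93}.

\begin{lemma} Let $U\subset\R^\nu$ be a ball and let $\alpha\in C_c^\infty(U\times U)$. Let $\Phi$ be real and smooth, with $\|\partial_y\partial_{\tilde y}\Phi+2I\|\le1$ on $U\times U$. Then the operator with kernel $\alpha\,e(\tau\Phi)$ has norm at most $C(1+|\tau|)^{-\nu/2}$ on $L^2(U)$. The constant depends only on $U$ and on bounds for finitely many derivatives of $\alpha$ and $\Phi$. \end{lemma}

\section{Estimation of the spherical average and proof of Theorem \ref{cap}}

Write $N=N(r)$ and put $\beta=N^{-1/(4d+12)}$. Thus
$$ \beta^{-2d-6}=N^{\frac12},\qquad \beta^{\frac12}=N^{-\kappa}. $$
By Minkowski's theorem there is a non-zero $q=(q',q_d)\in\Gamma$ with
\begin{equation}\label{minkowski} \delta:=|q'|\le\beta^2,\qquad |q|\lesssim\beta^{-2(d-1)}\le N^{\frac12}. \end{equation}
We distinguish two cases according to the size of $\delta$.

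\subsection{Nearly rational directions} Suppose that $\delta\le N^{1/2}r/R$. For each frequency $k$ of $g$, the number $k\cdot q$ lies in $k_0\cdot q+\Z$. By (\ref{parabola}) and (\ref{minkowski}),
$$ |k\cdot q-Rq_d|\lesssim r\delta+\frac{r^2}{R}|q|\lesssim N^{\frac12}\frac{r^2}{R}\le\Big(\frac rN\Big)^{\frac12}. $$
Since $N\le r$, the number $k\cdot q$ takes $O((r/N)^{1/2})$ values. Let $g_c$ be the part of $g$ with $k\cdot q=c$. Then
\begin{equation}\label{slices} |g|^2\lesssim(r/N)^{\frac12}\sum_c|g_c|^2. \end{equation}

Let $\pi$ be the orthogonal projection onto $q^\perp$. We have
$$ |g_c(x)|=\Big|\sum_{k\cdot q=c}a_ke(\pi k\cdot\pi x)\Big|. $$
The vectors $\pi k$ in this sum are distinct. They lie in one coset of $\Lambda\cap q^\perp$, which is a lattice of full rank in $q^\perp$ with shortest vector of length $\gtrsim1$. They also satisfy $\big||\pi k|^2-(R^2-c^2/|q|^2)\big|\le1$.

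The angle between $\omega$ and the line $\R q$ is $O(\delta)$, and $\delta\le r^{1/4}R^{-1/2}\le R^{-1/3}$. Identify $q^\perp$ with $\omega^\perp$ by a small rotation. By (O3), the map $\pi\circ X$ takes $\Sigma'$ diffeomorphically, with Jacobian $\approx1$, onto an ovaloid from a bounded family. Theorem \ref{main} in dimension $d-1$ therefore gives
$$ \int_{\Sigma'}|g_c(X(y))|^2d\sigma(y)\lesssim\sum_{k\cdot q=c}|a_k|^2. $$
Together with (\ref{slices}), this proves Theorem \ref{cap} in the first case.

\subsection{The remaining directions} Suppose now that $\delta>N^{1/2}r/R$. By (\ref{minkowski}),
\begin{equation}\label{Lzero} L_0:=|q|/\delta\lesssim\beta^8R/r. \end{equation}
Put $\gamma=q'/\delta$. Adding $q$ to $m$ moves $m'$ by a small step in the direction $\gamma$. As a result, few lattice vectors can project into a set that is thin in this direction.

\begin{lemma}\label{count} Let $\rho\ge\delta$ and $T\ge1$. Let $\Omega\subset\R^{d-1}$ have diameter $O(1)$, and suppose that it meets each line parallel to $\gamma$ in a set of diameter $O(\rho)$. Then
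$$ \#\{m\in\Gamma:\ m'\in\Omega,\ |m_d|\le T\}\lesssim\min\{T,\ \rho(T+L_0)\}. $$ \end{lemma}

\begin{proof} A cylinder of radius $O(1)$ and length $T\ge1$ contains $O(T)$ points of $\Gamma$, which is the first bound. For the second, consider the points $m+iq$, where $m$ is one of the vectors being counted and $i$ is an integer with $0\le i\le1/\delta$. They lie in a cylinder of radius $O(1)$ and length $O(T+L_0)$. By the hypothesis on $\Omega$, each of them arises from $O(\rho/\delta)$ pairs $(m,i)$. So there are $O((T+L_0)\rho/\delta)$ pairs, and each $m$ occurs in at least $1/\delta$ of them. \end{proof}

In the rest of this section $n$ denotes the normal of $\Sigma'$. Partition $\Sigma'$ into $O(1)$ small measurable sets $P$, each of one of the following two types. We attach parameters to $P$ according to its type:
\begin{itemize}
\item[(i)] $|n\cdot\gamma|\le\beta$ on $P$. Here we take $\epsilon=\beta$ and $\rho=\beta$.
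\item[(ii)] $n\cdot\gamma>\beta$ on $P$, or $n\cdot\gamma<-\beta$ on $P$. Here we take $\epsilon=\beta^3$ and $\rho=\beta^2$.
\end{itemize}
For both types,
\begin{equation}\label{parameters} \epsilon\ge\beta^3\ge N^{-\frac12}\ge r^{-\frac12},\qquad \rho\ge\delta,\qquad \rho\,\epsilon^{-\frac12}=\beta^{\frac12}. \end{equation}

\begin{lemma}\label{thin} An $O(\epsilon)$-neighborhood of $P$ meets each line parallel to $\gamma$ in a set of diameter $O(\rho)$. \end{lemma}

\begin{proof} Let $y,\tilde y\in P$ and $y-\tilde y=s\gamma+O(\epsilon)$. We must show that $|s|\lesssim\rho$. For type (i), (O1) gives
$$ |y-\tilde y|^2\lesssim(n(y)-n(\tilde y))\cdot(y-\tilde y)\lesssim\beta|s|+\epsilon|y-\tilde y|\lesssim\beta|y-\tilde y|+\beta^2. $$
Hence $|y-\tilde y|\lesssim\beta$, and so $|s|\lesssim\beta$. For type (ii), after interchanging $y$ and $\tilde y$ if necessary, $s$ and $n\cdot\gamma$ have opposite signs. Then $0\le n(y)\cdot(y-\tilde y)\le-\beta|s|+O(\epsilon)$, so $|s|\lesssim\epsilon/\beta=\rho$. \end{proof}

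We now estimate the right side of (\ref{average}) for one set $P$, with its value of $\epsilon$. Cut $P$ into non-empty cells $P_i$ by a grid of side $\epsilon$. Choose $y_i\in P_i$, and let $H_i$ be the restriction of $H$ to $P_i$. Call a triple $(i,\tilde\imath,m)$, with $|m_d|\le C_1L$, \emph{close} if
$$ |y_i-y_{\tilde\imath}+m'|\le C_3\epsilon, $$
where $C_3$ is a large constant.

Consider a triple that is not close, and let $y\in P_i$, $\tilde y\in P_{\tilde\imath}$. In the kernel of $T_m$ we have $r|t|\lesssim rL/R=\epsilon$, so (\ref{decay}) applies if $C_3$ is large enough. Also $|y-\tilde y+m'|\gtrsim\epsilon(1+|m'|)$ and $r\epsilon\ge r^{1/2}$. Taking $A=2d$, we see that the kernel is $O((1+|m'|)^{-2d})$. These bounds sum to $O(L)$ over $m$, and $\|H\|_1\lesssim1$. So the triples that are not close contribute $O(1)$ to the supremum in (\ref{average}).

In a close triple $|m'|\lesssim1$, and Lemma \ref{gauss} applies. Fix $i$. Each $m$ occurs with $O(1)$ values of $\tilde\imath$, and it occurs only if $m'$ lies in the $C_3\epsilon$-neighborhood of $P-y_i$. By Lemmas \ref{count} and \ref{thin}, the number of such $m$ with $|m_d|\le T$ is $O(\min\{T,\rho(T+L_0)\})$. We bound $\|T_m\|$ by $O(r)$ for the $O(1)$ vectors with $|m_d|<C_B$, and we split the others into dyadic ranges $|m_d|\approx T$. This gives
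\begin{align*} \sum_{\{(\tilde\imath,m):\ (i,\tilde\imath,m)\text{ close}\}}\|T_m\|&\lesssim r+\sum_{\substack{T\text{ dyadic}\\ 1\le T\lesssim L}}\Big(\frac RT\Big)^{\frac12}\min\{T,\ \rho(T+L_0)\}\\ &\lesssim r+(RL_0)^{\frac12}+\rho(RL)^{\frac12}. \end{align*}
The same bound holds when $\tilde\imath$ is fixed instead, with $y_{\tilde\imath}-P$ in place of $P-y_i$. Since
$$ |\langle T_mH_{\tilde\imath},H_i\rangle|\le\|T_m\|\left(\|H_i\|_2^2+\|H_{\tilde\imath}\|_2^2\right), $$
the supremum in (\ref{average}) is at most a constant times
$$ 1+\frac{r+(RL_0)^{\frac12}+\rho(RL)^{\frac12}}{L}=1+\frac{r^2}{\epsilon R}+\frac r\epsilon\Big(\frac{L_0}R\Big)^{\frac12}+\rho\Big(\frac r\epsilon\Big)^{\frac12}. $$
By (\ref{Lzero}), (\ref{parameters}) and the definition of $N$, this is
$$ \lesssim r^{\frac12}\left(N^{-\frac12}+N^{-\frac12}+\beta+\beta^{\frac12}\right)\lesssim r^{\frac12}N^{-\kappa}. $$
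Summing over the $O(1)$ sets $P$, we obtain Theorem \ref{cap}.

\section{Decomposition by angle of incidence and proof of Theorem \ref{main} and its corollaries}

\subsection{Proof of Theorem \ref{main}} Let $f(x)=\sum_{k\in S}a_ke(k\cdot x)$. Let $\theta_*$ be the power of $2$ with $40d\le R\theta_*^3<320d$, and let $\theta$ run over the powers of $2$ in $[\theta_*,1]$. To each $\theta$ we attach the length
$$ r=\theta^{-2}\le R^{\frac23} $$
and the standard grid of half-open cubes of side $r$. These grids are nested. For a cube $Q$ that meets $S$, let $f_Q$ be the part of $f$ with frequencies in $Q$, and let $a_Q$ be its sequence of coefficients. Let $\omega_Q$ be the direction of some point of $Q\cap S$. Then $|k-R\omega_Q|\le2dr$ for all $k\in Q\cap S$.

Fix a smooth function $b$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $k\in S$ and $x\in\Sigma$ put $b_\theta(k,x)=b(\omega_Q\cdot n(x)/\theta)$, where $Q$ is the cube of side $\theta^{-2}$ containing $k$. Since $b_1=1$,
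$$ 1=b_{\theta_*}+\sum_{\theta>\theta_*}(b_\theta-b_{\theta/2}). $$
The term with index $\theta$ depends on $k$ only through the cube $Q$ of side $\theta^{-2}$. Call it $c_Q(x)$. Thus, on $\Sigma$,
\begin{equation}\label{decomposition} f=\sum_\theta f_\theta,\qquad f_\theta=\sum_{Q\text{ of side }\theta^{-2}}c_Qf_Q. \end{equation}

If $\widetilde Q$ is the cube of side $4r$ containing $Q$, then $|\omega_Q-\omega_{\widetilde Q}|\le10dr/R\le\theta/4$. Hence $c_Q$ is supported in the band
$$ \Sigma_Q=\{x\in\Sigma:\ |\omega_Q\cdot n(x)|\le2\theta\}, $$
and for $\theta>\theta_*$ it vanishes where $|\omega_Q\cdot n|\le\theta/4$. Its derivatives of order $l$ are $O(\theta^{-l})$.

\begin{lemma}\label{band} For any coefficients on $Q\cap S$ we have
$$ \int_{\Sigma_Q}|f_Q|^2d\sigma\lesssim N(r)^{-\kappa}\|a_Q\|^2. $$ \end{lemma}

\begin{proof} If $\theta\gtrsim1$, then $\#(Q\cap S)\lesssim1$ and $N(r)\approx1$, so we may assume that $\theta$ is small. Put $\omega=\omega_Q$, and parametrize $\Sigma_Q$ by
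$$ p_s(\nu)=p\big(\sqrt{1-s^2}\,\nu+s\omega\big),\qquad \nu\in S^{d-1}\cap\omega^\perp,\quad|s|\le2\theta. $$
Then $d\sigma\approx d\nu\,ds$. By (O2) and (O3), $\pi_\omega\circ p_s$ is a diffeomorphism, with Jacobian $\approx1$, onto an ovaloid in $\omega^\perp$ from a bounded family. So the image of $p_s$ is the graph over this ovaloid of a function $\zeta$ that is bounded in $C^\infty$. Apply Theorem \ref{cap} for each $s$, integrate in $s$, and use $\theta r^{1/2}=1$. \end{proof}

For $\theta>\theta_*$, split $c_Q$ into two smooth functions according to the sign of $\omega_Q\cdot n$. This splits $f_\theta$ into two sums, which are treated in the same way. We keep the notation $c_Q$ and $f_\theta$ for the part with positive sign, so that
\begin{equation}\label{sign} \theta/4\le\omega_Q\cdot n\le2\theta\quad\text{on the support of }c_Q,\quad\text{if }\theta>\theta_*. \end{equation}

\begin{lemma}\label{orthogonal} Let $Q,Q'$ be cubes of side $r=\theta^{-2}$ that meet $S$. Put $v=R(\omega_Q-\omega_{Q'})$ and $J=|v|/r$. Then
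$$ \Big|\int_\Sigma c_Qf_Q\,\overline{c_{Q'}f_{Q'}}\,d\sigma\Big|\lesssim(1+J)^{-d-1}N(r)^{-\kappa}\|a_Q\|\,\|a_{Q'}\|. $$ \end{lemma}

Assume this for the moment. Since $|v|=\operatorname{dist}(Q,Q')+O(r)$, the factors $(1+J)^{-d-1}$ have bounded sum over $Q'$ for each $Q$. By Schur's test,
$$ \|f_\theta\|_{L^2(\Sigma)}\lesssim N(\theta^{-2})^{-\frac\kappa2}\|a\|\le\left(\theta^\kappa+(R\theta^3)^{-\frac\kappa2}\right)\|a\|. $$
Both terms have bounded sum over the powers of $2$ in $[\theta_*,1]$. So (\ref{decomposition}) gives $\|f\|_{L^2(\Sigma)}\lesssim\|a\|$, which is Theorem \ref{main}.

\begin{proof}[Proof of Lemma \ref{orthogonal}] If $J\lesssim1$, the estimate follows from Lemma \ref{band}, so let $J$ be large. Write
$$ f_Q(x)=e(R\omega_Q\cdot x)g_Q(x),\qquad g_Q(x)=\sum_{k\in Q\cap S}a_ke(\eta_k\cdot x),\qquad \eta_k=k-R\omega_Q, $$
and similarly for $Q'$. By (\ref{parabola}),
\begin{equation}\label{eta} |\eta_k|\lesssim r,\qquad |\eta_k\cdot\omega_Q|\lesssim r^2/R\le\theta^{-1}. \end{equation}
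The integral to be estimated is $\int e(v\cdot x)c_Qc_{Q'}g_Q\overline{g_{Q'}}\,d\sigma$.

Put $\hat v=v/|v|$. Using a fixed partition of unity in the variable $\hat v\cdot n$, split the integral into a part where $|\hat v\cdot n|\le\frac34$ and a part where $|\hat v\cdot n|\ge\frac12$. In each part we integrate by parts along a tangent vector field $Z$. Call a function \emph{tame} if, on the support of that part, it is $O(1)$ and so is each of its iterated derivatives along $Z$. We shall choose $Z$ with the following properties.
\begin{itemize}
\item[(a)] The cutoffs and $\operatorname{div}Z$ are tame.
\item[(b)] $v\cdot Z=J\phi$, where $\phi$ is tame and $|\phi|\gtrsim1$.
\item[(c)] For $k$ in either cube, $\eta_k\cdot Z$ is a linear combination, with coefficients $O(1)$, of $O(1)$ tame functions that do not depend on $k$.
\end{itemize}

In the first part take $Z=r^{-1}(\hat v-(\hat v\cdot n)n)$. The field $rZ$ is bounded in $C^\infty$, and $r\ge\theta^{-1}$. This gives (a), and together with (\ref{eta}) it gives (c). Property (b) holds with $\phi=1-(\hat v\cdot n)^2$.

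Next consider the second part. On the support of $c_Qc_{Q'}$ we have $|v\cdot n|\le4R\theta$, so this part is empty unless $|v|\le8R\theta$. For $\theta=\theta_*$ that would give $J\le8R\theta_*^3\lesssim1$. We may therefore assume that $\theta>\theta_*$ and $|\omega_Q-\omega_{Q'}|\le8\theta$. Put
$$ \bar\omega=\frac{\omega_Q+\omega_{Q'}}2,\qquad \alpha=\frac{\bar\omega\cdot n}{\theta},\qquad Z=\theta\big(\bar\omega-(\bar\omega\cdot n)n\big)=\theta\bar\omega-r^{-1}\alpha n. $$
By (\ref{sign}), $\frac14\le\alpha\le2$ on the support. The field $Z/\theta$ is bounded in $C^\infty$, so (a) holds, and $\alpha$ and $n$ are tame. Since $v\cdot\bar\omega=0$, property (b) holds with $\phi=-\alpha\,\hat v\cdot n$. Finally,
$$ \eta_k\cdot Z=\theta\,\eta_k\cdot\bar\omega-(\eta_k/r)\cdot\alpha n, $$
and $|\eta_k\cdot\bar\omega|\lesssim\theta^{-1}+r\theta\lesssim\theta^{-1}$ by (\ref{eta}). This is (c).

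By (b), a smooth amplitude $\Psi$ supported in the part under consideration satisfies
$$ \int_\Sigma e(v\cdot x)\Psi\,d\sigma=-\frac1{2\pi iJ}\int_\Sigma e(v\cdot x)\operatorname{div}\Big(\frac{\Psi Z}{\phi}\Big)d\sigma. $$
Apply this identity $d+1$ times. By (a), (b) and (c), the resulting amplitude is a sum of $O(1)$ terms of the form $\varphi\,\tilde g_Q\overline{\tilde g_{Q'}}$. Here $\varphi$ is bounded and supported in $\Sigma_Q\cap\Sigma_{Q'}$, and $\tilde g_Q,\tilde g_{Q'}$ are obtained from $g_Q,g_{Q'}$ by multiplying the coefficients by bounded numbers. The Cauchy--Schwarz inequality and Lemma \ref{band} finish the proof. \end{proof}

\subsection{Proof of Corollary \ref{quasimode} and Corollary \ref{schrodinger}} Near any of its points, $\Sigma$ lifts to a graph in $\R^d$ that agrees to second order with an ellipsoid. Multiply the difference of the two graphing functions by a smooth cutoff to a small ball. The result is small in $C^2$, so a neighborhood of the point lies on an ovaloid. By compactness and Theorem \ref{main},
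\begin{equation}\label{window} \|u\|_{L^2(\Sigma)}\lesssim\|u\|_{L^2(\T)} \end{equation}
whenever, for some $\lambda$, all frequencies of $u$ satisfy $\big||k|^2-\lambda\big|\le1$. This contains Conjecture \ref{conjecture}.

Now let $u\in H^2(\T)$, and let $u_j$, $j\in\Z$, be the part of $u$ with $j\le|k|^2-E/4\pi^2<j+1$. By (\ref{window}) and the Cauchy--Schwarz inequality,
$$ \|u\|_{L^2(\Sigma)}\lesssim\sum_j\|u_j\|_2\lesssim\Big(\sum_j(1+j^2)\|u_j\|_2^2\Big)^{\frac12}\lesssim\|u\|_2+\|(\Delta+E)u\|_2, $$
which proves Corollary \ref{quasimode}.

For Corollary \ref{schrodinger} we may assume that $u=\sum a_ke(k\cdot x)$ is a trigonometric polynomial. Choose a Schwartz function $\varphi$ with $|\varphi|\ge1$ on $[0,2\pi]$ and $\widehat\varphi$ supported in $[-1,1]$. After rescaling $t$, Plancherel's theorem gives
$$ \int_0^1|e^{it\Delta}u(x)|^2dt\le\int_\R\Big|\sum_ka_k\widehat\varphi(|k|^2-\lambda)e(k\cdot x)\Big|^2d\lambda. $$
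Integrate over $\Sigma$ and apply (\ref{window}) for each $\lambda$. The result is $O(\|\widehat\varphi\|_2^2\|a\|^2)$, as required.

\section{Wider shells and the sharpness of Theorem \ref{main}}

A single exponential shows that the constant in Theorem \ref{main} cannot decay with $\lambda$. We now check that the width of the shell is also optimal for every ovaloid in dimension $d\ge2$.

Let $\Lambda=\Z^d$, let $R$ be an integer, and let $W$ be large. Choose $x_0\in\Sigma$ such that the last coordinate of $n(x_0)$ is zero, and put
$$ f(x)=e(Rx_d)\sum_{\{\xi\in\Z^{d-1}:\ |\xi|^2\le W\}}e(\xi\cdot(x'-x_0')). $$
The frequencies of $f$ satisfy $0\le|k|^2-R^2\le W$, and $\|a\|^2\approx W^{(d-1)/2}$.

For a small constant $c$, we have $|f|\gtrsim W^{(d-1)/2}$ in the tube $|x'-x_0'|\le cW^{-1/2}$. The axis of this tube is tangent to $\Sigma$ at $x_0$. Hence the tube contains a piece of $\Sigma$ of size $\approx W^{-1/4}$ along the axis and $\approx W^{-1/2}$ in the other $d-2$ tangent directions. It follows that
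$$ \int_\Sigma|f|^2d\sigma\gtrsim W^{d-1}\,W^{-\frac{d-2}2}\,W^{-\frac14}\approx W^{\frac14}\|a\|^2. $$
Thus no uniform bound holds for shells of unbounded width. In this example the direction of propagation is rational. That is the case treated in Section 4.1, where the width $1$ is carried down to the lower dimension.

\begin{thebibliography}{99}

\bibitem{AM14} N. Anantharaman and F. Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. \textbf{16} (2014), 1253--1288.

\bibitem{B93} J. Bourgain, \emph{Eigenfunction bounds for the Laplacian on the $n$-torus}, Internat. Math. Res. Notices (1993), 61--66.

\bibitem{BR09} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 1249--1253.

\bibitem{BR12} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. \textbf{22} (2012), 878--937.

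\bibitem{BGT07} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. \textbf{138} (2007), 445--486.

\bibitem{BGSZ25} N. Burq, P. Germain, M. Sorella and H. Zhu, \emph{Trace and observability inequalities for Laplace eigenfunctions on the torus}, preprint (2025).

\bibitem{GS94} A. Greenleaf and A. Seeger, \emph{Fourier integral operators with fold singularities}, J. Reine Angew. Math. \textbf{455} (1994), 35--56.

\bibitem{HR20} H. Hezari and G. Rivi\`ere, \emph{Equidistribution of toral eigenfunctions along hypersurfaces}, Rev. Mat. Iberoam. \textbf{36} (2020), 435--454.

\bibitem{Ho73} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{Hu09} R. Hu, \emph{$L^p$ norm estimates of eigenfunctions restricted to submanifolds}, Forum Math. \textbf{21} (2009), 1021--1052.

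\bibitem{HZ21} X. Huang and C. Zhang, \emph{Restriction of toral eigenfunctions to totally geodesic submanifolds}, Anal. PDE \textbf{14} (2021), 861--880.

\bibitem{IR07} A. Iosevich and M. Rudnev, \emph{Erd\H os distance problem in vector spaces over finite fields}, Trans. Amer. Math. Soc. \textbf{359} (2007), 6127--6142.

\bibitem{Ja97} D. Jakobson, \emph{Quantum limits on flat tori}, Ann. of Math. \textbf{145} (1997), 235--266.

\bibitem{Mat87} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets}, Mathematika \textbf{34} (1987), 207--228.

\bibitem{St93} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{Ta98} D. Tataru, \emph{On the regularity of boundary traces for the wave equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{26} (1998), 185--206.

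\end{thebibliography}

\end{document}
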